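\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\pr}{\partial_\rho}
\newcommand{\px}{\partial_x}
\newcommand{\cU}{\mathcal U}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\hi}{\mathrm{hi}}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\step}[1]{\medskip\noindent\underline{\it #1}:}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sech}{sech}
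\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[The $\phi^4$ kink in two space dimensions]{On the asymptotic stability of the $\phi^4$ kink in two space dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the planar kink of the $\phi^4$ model on $\R^{1+2}$ is asymptotically stable under small, smooth, compactly supported perturbations, without any symmetry assumption. Up to a displacement of the kink that asymptotically solves the 1D wave equation, the perturbation decays uniformly at the rate $t^{-1/2}$. The internal mode exhibits modified scattering with a logarithmic gain of decay along rays. This settles the two-dimensional case of a problem left open by Cuccagna, who treated three space dimensions. The threshold resonance of the linearized operator is handled by the local decay and phase-filtering method of Lindblad, L\"uhrmann, Schlag, and Soffer.
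\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the $(1+2)$-dimensional $\phi^4$ model near its planar kink $H(x)=\tanh(x)$,
\begin{equation}\label{eq:phi4}
\left\{\begin{aligned}
(\partial_t^2-\px^2-\partial_y^2)\phi&=2\phi(1-\phi^2)\ \text{ on }\R^{1+2},\\
(\phi,\partial_t\phi)|_{t=0}&=(H+\phi_0,\phi_1),
\end{aligned}\right.
\end{equation}
where $\phi_0,\phi_1\in C_c^\infty(\R^2)$ are real-valued and small. The factor $2$ can be removed by scaling. Since the energy is nonnegative and the nonlinearity is subcritical, the solution is global and smooth. Our goal is to determine its behavior as $t\to\infty$.

\subsection{Motivation}

Planar kinks are the basic model of domain walls in relativistic field theory. Linearizing \eqref{eq:phi4} at $H$ gives the operator $\partial_t^2-\partial_y^2+L$ with
\[
L=-\px^2+4+V(x),\qquad V(x)=-6\sech^2(x).
\]
The operator $L$ has a zero mode $Y_0$, an internal mode $Y$ with eigenvalue $\mu^2$, and a threshold resonance $\varphi$ at the edge of its continuous spectrum $[4,\infty)$. They are given by
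\[
Y_0=M^{-\frac12}H',\quad M=\tfrac43,\qquad
Y=\sqrt{\tfrac32}\tanh(x)\sech(x),\quad \mu=\sqrt3,\qquad
\varphi=\tfrac12(3\tanh^2(x)-1).
\]
Each of them generates a wave that travels along the wall and disperses at most in the single variable $y$. The first wave does not decay, and the second decays like $t^{-1/2}$. They are coupled to each other and to the radiation by quadratic terms, and some of these couplings are resonant. The problem thus retains many difficulties of the one-dimensional theory.

\subsection{Previous results}

The closest earlier work is due to Cuccagna \cite{Cuc}, who proved the asymptotic stability of the planar $\phi^4$ kink under compactly supported perturbations in three space dimensions. There the internal mode decays like $t^{-1}$ and the displacement of the wall tends to zero. The corresponding problem in dimensions two and one is stated as open after Theorem~1.1 of \cite{Cuc}. To our knowledge the two-dimensional case has remained open. In the physics literature, a parametric resonance between the internal mode and the transverse oscillations of the wall is studied in \cite{BBM,BJQU}.

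On the line, Kowalczyk-Martel-Mu\~noz \cite{KMM} proved local asymptotic stability of the $\phi^4$ kink under odd perturbations. Delort-Masmoudi \cite{DM} obtained dispersive estimates for odd perturbations of size $\eps$ up to times $\eps^{-4+c}$. Oddness removes both $Y_0$ and $\varphi$. Without symmetry, local asymptotic stability is known for classes of kinks that have no threshold resonance, see Kowalczyk-Martel-Mu\~noz-Van den Bosch \cite{KMMV} and, in the presence of an internal mode, Chen-Li-Yang \cite{CLY}. Chen-L\"uhrmann \cite{CL} treated the sine-Gordon kink, which has a threshold resonance but no internal mode. Chen-Diebou-Kairzhan-Pusateri \cite{CDKP} obtained global decay with an internal mode when the potential is generic and the non-localized nonlinearity is quartic.

Our method comes from the work of Lindblad-L\"uhrmann-Schlag-Soffer \cite{LLSS} on 1D Klein-Gordon equations with a threshold resonance and a localized quadratic nonlinearity, which builds on \cite{LLS}. They show that the slow local decay is carried by the resonance function alone, which oscillates at the threshold frequency. Subtracting it, or differentiating in time after filtering out this oscillation, restores integrable local decay for the linear flow. Localized quadratic terms can then be integrated by parts in time.

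\subsection{Main result}

For data supported in $\{x^2+y^2\le R^2\}$ we set $\rho_0=R+1$ and introduce hyperbolic coordinates along the wall,
\[
t+\rho_0=\rho\cosh\eta,\qquad y=\rho\sinh\eta,\qquad \tau=\log(\rho/\rho_0).
\]

\begin{theorem}\label{thm:main}
For every $R>0$ there exist $\eps_0,C>0$ with the following property. Let $\phi_0,\phi_1$ be smooth, real-valued, and supported in $\{x^2+y^2\le R^2\}$, with
\[
\eps:=\|(\phi_0,\phi_1)\|_{H^{14}\times H^{13}}\le\eps_0 .
\]
Then for $t\ge0$ the solution to \eqref{eq:phi4} decomposes as
\[
\phi(t,x,y)=H(x-h(t,y))+w(t,x,y),\qquad \int_\R w\,H'(x-h)\,dx=0,
\]
and the following statements hold.
\begin{itemize}
\item[(i)] (Decay) For all $t\ge0$ and $y\in\R$,
\begin{equation}\label{eq:decay}
|h(t,y)|\le C\eps,\qquad \|w(t,\cdot,y)\|_{H^1_x}\le C\eps\jap t^{-\frac12}.
\end{equation}
\item[(ii)] (Displacement) There are continuous functions $f_\pm$ with finite limits at $\pm\infty$ such that
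\[
\lim_{t\to\infty}\,\sup_{y\in\R}|h(t,y)-f_+(t+y)-f_-(t-y)|=0 .
\]
In particular, $\phi(t)$ converges to a fixed translate of $H$, uniformly on $\{|y|\le ct\}$ for each $c<1$.
\item[(iii)] (Internal mode) There is $a\in H^2(\R;\mathbb C)$ with $\|a\|_{H^2}\le C\eps$ such that for $\rho\ge\rho_0$
\begin{equation}\label{eq:asymp}
\int_\R w\,Y(x-h)\,dx=\rho^{-\frac12}\Re\Big(e^{i\mu\rho}a(\eta)\big(1+2\Gamma|a(\eta)|^2\tau\big)^{-\frac12+\frac{i\beta}{2\Gamma}}\Big)+O\big(\eps\rho^{-\frac12-\frac1{100}}\big).
\end{equation}
Here $\beta\in\R$ is an absolute constant and $\Gamma=\dfrac{9\sqrt6\,\pi^2}{8\sinh^2(\sqrt2\,\pi)}$.
\end{itemize}
\end{theorem}

\noindent We add some comments.
\begin{itemize}
\item[(a)] No parity or spectral assumption is made. The zero mode, the internal mode, and the threshold resonance are all present.
\item[(b)] On rays with $a(\eta)\ne0$ the amplitude in \eqref{eq:asymp} is asymptotic to $(2\Gamma\rho\log\rho)^{-1/2}$, independently of the data. Such rays occur by Remark~\ref{rem:sharp}, so the exponent $\frac12$ in \eqref{eq:decay} is optimal.
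\item[(c)] The logarithm is caused by a localized resonant source of the form $e^{2i\mu\rho}/\rho$, the analogue of the source in \cite{LLSS}. Here it acts back on the internal mode through the Fermi Golden Rule of Sigal \cite{Sig} and Soffer-Weinstein \cite{SW}. Its validity for the $\phi^4$ kink is known \cite{MM,KMM,DM}, and we recompute the constant in Lemma~\ref{lem:G}.
\item[(d)] The proof uses the dispersion in $y$ and does not apply to the one-dimensional problem.
\end{itemize}

\subsection{Proof ideas}

As in \cite{Cuc}, which follows \cite{Kl,DFX}, we take $\rho$ as the time variable. After factoring out $\rho^{-1/2}$, the perturbation solves an equation of the schematic form
\[
\pr^2v+Lv-\rho^{-2}\partial_\eta^2v=-6\rho^{-\frac12}Hv^2-2\rho^{-1}v^3 .
\]
On a time interval $[T,2T]$ the quadratic term is too large by a factor $T^{1/2}$. A normal form in the sense of Shatah \cite{Sh} reduces it to terms that are localized in $x$. To keep the equation semilinear, we do not pass to the frame of the moving kink. We use instead an intertwining operator that differs from the identity by a localized smoothing operator.

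The missing factor $T^{1/2}$ is recovered with the idea of \cite{LLSS}. Locally in $x$, the radiation is the sum of a part that is square integrable in time and a part whose phase-filtered derivative is square integrable. The threshold thus acts like a third discrete mass, next to $0$ and $\mu$, and only finitely many scalar phases occur. They are functions of the transverse wave number $\xi/\rho$, where $\xi$ is dual to $\eta$. Where they vanish at wave number zero, there is a null structure that appears once the resonance is subtracted. Their other zeros are crossed transversally as $\rho$ increases. We absorb these crossings into a weight depending on time and frequency, in the spirit of \cite{Al,BM}. The outcome is slow growth of high norms in $\eta$.

This argument requires a low norm to be uniformly bounded. For the internal mode this follows from the Fermi Golden Rule. The resulting damping makes the source of the radiation square integrable. Conservation of momentum, which is also used to control the modulation in \cite{CLY}, then bounds $h$.

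\subsection{Notation and conventions}

We write $\jap x=(1+x^2)^{1/2}$, and $\jap{f,g}=\int_\R fg\,dx$ is the bilinear pairing. The weighted spaces in $x$ have the norms $\|f\|_{H^s_\sigma}=\|\jap x^\sigma f\|_{H^s}$, and $L^2_\sigma=H^0_\sigma$. An unadorned norm is the $L^2$ norm in all variables other than time. The projection onto the continuous spectral subspace of $L$ is $P_c$, the projection onto $Y_0^\perp$ is $P$, and $\Lambda=\sqrt L$. The variables dual to $x$ and $\eta$ are $p$ and $\xi$. For integers $n\ge0$, the \emph{block} $f_n$ is the Fourier restriction of $f$ to $n\le|\xi|<n+1$.

We fix a sufficiently small absolute constant $\delta>0$. The notation $T^{b+}$ means $T^{b+C\delta}$ with $C$ independent of $\delta$. Implicit multiplicative constants may depend on $R$ and $\delta$.

\section{Spectral and Scattering Theory}

\subsection{Spectral theory and the wave operator}

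The potential $V$ is reflectionless, and its Jost solutions give the distorted Fourier basis
\[
e(x,p)=\frac{e^{ipx}}{\sqrt{2\pi}}\,\frac{3\tanh^2(x)-1-p^2-3ip\tanh(x)}{(1-ip)(2-ip)} .
\]
By standard scattering theory (see \cite{DT} or \cite[Section 2.1]{LLSS}), the operator $\Omega f=\int e(\cdot,p)\hat f(p)\,dp$ satisfies
\[
\Omega^*\Omega=1,\qquad\Omega\Omega^*=P_c,\qquad L\Omega=\Omega(4-\px^2).
\]
It is real and has the form $\sum_{j=0}^2\tanh^j(x)\gamma_j(-i\px)$ with smooth rational symbols $\gamma_j$ of order $-j$. Hence $\Omega$ and $\Omega^*$ are bounded on all spaces $H^s_\sigma$ and $L^q$, and functions of $L$ inherit the mapping properties of Fourier multipliers. Also $\Omega1=\varphi$. We set
\[
\tilde f(p)=\widehat{\Omega^*f}(p),\qquad D=\Omega\px\Omega^*,\qquad J=D\Lambda^{-1}P_c .
\]
The operators $D$ and $J$ are real, antisymmetric, and commute with $L$.

\begin{lemma}[Subtracting the resonance]\label{lem:subtract}
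Every $f\in P_cL^2$ splits linearly as $f=c(f)\varphi+f^\flat$ with $|c(f)|\les\|f\|_{L^2_{-5}}$ and $\|f^\flat\|_{L^2_{-5}}\les\|Jf\|_{L^2_{-3}}$.
\end{lemma}
\begin{proof}
Let $g=\Omega^*f$ and $c(f)=\jap{\chi,g}$, where $\chi\in C_c^\infty(-1,1)$ has integral one. Then $\|\px g\|_{H^{-1}_{-3}}\les\|Jf\|_{L^2_{-3}}$. Poincar\'e's inequality gives $\|g-c(f)\|_{L^2(-l,l)}\les l^4\|\px g\|_{H^{-1}_{-3}}$ for $l\ge1$. Sum over dyadic $l$ and apply $\Omega$.
\end{proof}

\begin{lemma}\label{lem:G}
Let $G=P_c(6HY^2)$ and $G_h=e^{-hD}G$. Then $G_h=JG_h^1$, where $G_h$ and $G_h^1$ depend smoothly on $h\in\R$ with values in each $L^2_\sigma$. Moreover, $|\tilde G(\pm\sqrt8)|^2=54\pi/\sinh^2(\sqrt2\,\pi)$.
\end{lemma}
\begin{proof}
The function $\tilde G$ is Schwartz, and $\tilde G(0)=0$ because $HY^2$ is odd and $\varphi$ is even. This gives the first claim. Next let $q=-ip$ and $\mathcal I_j=\int e^{qx}\tanh^j(x)\sech^2(x)\,dx$. Then $\mathcal I_0=\pi p/\sinh(\pi p/2)$, and integration by parts gives $(j+2)\mathcal I_{j+1}=j\mathcal I_{j-1}+q\mathcal I_j$. For $p^2=8$ we find
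\[
(\mathcal I_1,\dots,\mathcal I_5)=\big(\tfrac q2,-1,0,-\tfrac35,-\tfrac q{10}\big)\mathcal I_0 .
\]
Since $6HY^2=9\tanh^3\sech^2$, we obtain
\[
\sqrt{2\pi}\,(1+ip)(2+ip)\tilde G(p)=9(3\mathcal I_5-9\mathcal I_3-3q\mathcal I_4)=\tfrac{27}2q\,\mathcal I_0,
\]
which yields the stated value.
\end{proof}

\subsection{A localized substitute for translations}

Let $\mathfrak S$ be the Banach algebra of operators that are bounded from $H^s_{-10}$ to $H^{s+1}_{10}$ for $s=-1,0$. It is closed under transposition. For real $h$ define
\[
K=\px-D,\qquad K_h=e^{-hD}Ke^{hD},\qquad \cU_h=e^{-h\px}e^{hD}.
\]
The operator $K_h$ is real and antisymmetric. The operator $\cU_h$ is orthogonal and conjugates $L$ to the operator with potential $V(\cdot-h)$. It plays the role of Kato's adiabatic transport \cite{Kato}. Directly from the definitions,
\begin{equation}\label{eq:U}
\partial_h\cU_h=-\cU_hK_h,\qquad \cU_h^*\px\cU_h=K_h+D .
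\end{equation}

\begin{lemma}\label{lem:U}
The operators $\cU_h-1$ and $K_h$ extend to holomorphic $\mathfrak S$-valued functions of $|h|<1$. Moreover, $\cU_hf=f(\cdot-h)$ for $f\in\{Y_0,Y,\varphi\}$.
\end{lemma}
\begin{proof}
We have $K=\px(1-P_c)+[\px,\Omega]\Omega^*$. The commutator involves only $\gamma_1$ and $\gamma_2$, with exponentially decaying coefficients, so $K\in\mathfrak S$. The operator $K^{(h)}=e^{-h\px}Ke^{h\px}$ is obtained by replacing $x$ with $x-h$ in all coefficients. It is therefore holomorphic with values in $\mathfrak S$. The first claim now follows from the linear equation $\partial_h\cU_h=-K^{(h)}\cU_h$ and from $K_h=\cU_h^*K^{(h)}\cU_h$. For the three listed functions $Df=0$, so $f(\cdot-h)$ solves the same equation in $L^2_{-10}$ as $\cU_hf$.
\end{proof}

\subsection{Decay estimates for the Klein-Gordon propagator}

We need versions of the local decay estimates of \cite[Section 2.3]{LLSS} for a time-dependent mass. Let either $k(\rho)=k_0/\rho$ with $k_0\ge0$ on an interval $I\subset[T,2T]$, or $k\equiv0$ on an arbitrary interval $I$. Set
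\[
\bar k=1+\sup_Ik,\qquad A=\sqrt{L+k^2},\qquad U(\rho,s)=\exp\Big(i\int_s^\rho A\Big)P_c .
\]
For $\lambda>0$ we split $f\in P_cL^2$ into $f^\lo=\lambda^2(L-4+\lambda^2)^{-1}f$ and $f^\hi=f-f^\lo$. Then
\begin{equation}\label{eq:lo}
\|f^\lo\|_{L^\infty_x}\les\lambda^{\frac12}\|f\|,\qquad
\big(A-\sqrt{4+k^2}\big)f^\lo=\lambda^2\big(A+\sqrt{4+k^2}\big)^{-1}f^\hi .
\end{equation}
The multiplier on the right has norm $\les\lambda^2/\bar k$ on each $H^s_\sigma$.

\begin{lemma}[Local decay]\label{lem:smooth}
Let $f\colon I\to P_cL^2$ solve $\pr f=iAf+F_1+F_2$, and set
\[
\mathfrak n=\|f(\inf I)\|+\|F_1\|_{L^2_IL^2_3}+\|F_2\|_{L^1_IL^2}.
\]
Then
\begin{equation}\label{eq:hi}
\|f^\hi\|_{L^2_IL^2_{-3}}\les(1+\bar k/\lambda)\mathfrak n,\qquad
\|f^\hi\|_{L^2_IH^{-1}_{-3}}\les(1+\bar k/\lambda^2)\mathfrak n .
\end{equation}
If $\bar k\les1$, then also
\begin{gather}
\|\Lambda^{-j}JU(\rho,s)\|_{L^2_3\to L^2_{-3}}\les\jap{\rho-s}^{-\frac32},\qquad j=0,1,\label{eq:32}\\
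\|Jf\|_{L^2_IL^2_{-3}}\les\mathfrak n,\qquad
\Big\|\int_IU(\rho,s)JF(s)\,ds\Big\|\les\|F\|_{L^2_IL^2_3}.\label{eq:J}
\end{gather}
\end{lemma}
\begin{proof}
After conjugation by $\Omega$ we have to estimate
\[
\int e^{i\Theta(p)}g(p)\hat F(p)\overline{\hat E(p)}\,dp,\qquad\Theta(p)=\int_s^\rho\sqrt{4+p^2+k^2},
\]
for $F,E\in L^2_3$ and a bounded symbol $g$. Decompose smoothly into dyadic pieces $|p|\simeq\ell$, and suppose that $|g^{(j)}|\les g_\ell\ell^{-j}$ there for $j\le2$. With $t=|\rho-s|$ we have $|\Theta'|\simeq t\ell/(\ell+\bar k)$ and $|\Theta^{(j+1)}|\les\ell^{-j}|\Theta'|$. Integrating by parts twice or not at all, we bound the piece by
\begin{align*}
&g_\ell\,\ell\,\jap{t\ell^2/\bar k}^{-2}\|F\|_{L^2_3}\|E\|_{L^2_3}&&\text{if }\ell\le1,\\
&g_\ell\jap{t\ell/(\ell+\bar k)}^{-2}\|\hat F\|_{H^2(|p|\simeq\ell)}\|\hat E\|_{H^2(|p|\simeq\ell)}&&\text{if }\ell\ge1.
\end{align*}
Apply Young's inequality in time for each $\ell$, and then Cauchy-Schwarz in $\ell\ge1$. The operator with kernel $gU(\rho,s)$, retarded or not, thus maps $L^2_IL^2_3$ to $L^2_IL^2_{-3}$ with norm at most a constant times
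\[
\sum_{\ell\le1}g_\ell\frac{\bar k}\ell+\sup_{\ell\ge1}g_\ell\frac{\ell+\bar k}{\ell}.
\]
The same bound for $|g|^2$ and the $TT^*$ argument control the free evolution, and then the contribution of $F_2$ by Minkowski's inequality. The choices $g=p^2/(p^2+\lambda^2)$ and $g=\jap p^{-1}p^2/(p^2+\lambda^2)$ give \eqref{eq:hi}.

The symbol of $\Lambda^{-j}J$ is odd and $\Theta$ is even. Hence only the odd part of $\hat F\overline{\hat E}$ contributes, which gains a factor $\ell$ for $\ell\le1$. Since $\sum_{\ell\le1}\ell^3\jap{t\ell^2}^{-2}\les\jap t^{-3/2}$, we obtain \eqref{eq:32}. The same decay holds for $J^2$, where $g_\ell=\ell^2$ for $\ell\le1$. Now \eqref{eq:J} follows as before and by duality.
\end{proof}

We also use the estimate $\|e^{it\sqrt{4-\px^2}}f\|_{L^6(\R^2)}\les\|f\|_{H^{1/2}}$ of Strichartz \cite{Str}. By means of $\Omega$ it carries over to $e^{it\Lambda}P_c$.

\subsection{Phase-filtered waves}

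The next definition and lemma isolate the integration by parts of \cite[Section 3]{LLSS}. Let $I\subset[T,2T]$, $T^{-1/2}\les\nu\le1$, and $|I|\les\nu T$.

\begin{definition}
Let $X\hookrightarrow Z$ be normed spaces. We call $f\colon I\to X$ a \emph{wave} of frequency $\omega(\rho)\in\R$ and size $\mathsf s$ if $f=f'+f''$ with
\[
\|f'\|_{L^\infty_IX}+\|f''\|_{L^\infty_IX}\le\mathsf s,\qquad
\|f''\|_{L^1_IZ}\le T^{\frac12}\mathsf s,\qquad
\|(\pr-i\omega)f'\|_{L^1_IZ}\le\nu T^{\frac12}\mathsf s .
\]
\end{definition}

Changing $\omega$ by $O(T^{-1/2})$ changes the size by at most a constant factor.

\begin{lemma}\label{lem:osc}
Let $\cT(\rho)$ be an $r$-linear form such that $\cT$ and $\rho\pr\cT$ are bounded by $\|f_i\|_{Z_i}\prod_{j\ne i}\|f_j\|_{X_j}$ for every $i$. Let $f_j$ be waves of frequencies $\omega_j$ and sizes $\mathsf s_j$, and set $\Phi=\sum_j\omega_j$. Suppose that either $\nu\les T^{-1/2}$, or $|\Phi|\gtrsim\nu$ and $|\rho\pr\Phi|\les1+|\Phi|$ on $I$. Then
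\begin{equation}\label{eq:osc}
\Big|\int_I\rho^{-\frac12}\cT(f_1,\dots,f_r)\,d\rho\Big|\le C^r\prod_j\mathsf s_j .
\end{equation}
\end{lemma}
\begin{proof}
In the first case $|I|\les T^{1/2}$ and the claim is immediate. In the second case, the $L^1$ bounds on $f_j''$ allow us to replace each $f_j$ by $f_j'$. Write $\mathbf f=(f_1',\dots,f_r')$. Then
\[
i\Phi\,\cT(\mathbf f)=\pr\big[\cT(\mathbf f)\big]-(\pr\cT)(\mathbf f)-\sum_j\cT\big(\dots,(\pr-i\omega_j)f_j',\dots\big).
\]
Multiply by $\rho^{-1/2}/(i\Phi)$ and integrate. The supremum and the total variation of this factor on $I$ are $O(T^{-1/2}\nu^{-1})$, and \eqref{eq:osc} follows.
\end{proof}

\section{Evolution Equations}

\subsection{Modulation}

By finite speed of propagation, $\phi-H$ is supported in $\{x^2+y^2\le(t+R)^2\}$. On this set
\begin{equation}\label{eq:supp}
e^{|\eta|}\le\rho,\qquad|x|\le\rho,\qquad t\le\rho^2 .
\end{equation}
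Its part with $\rho\le\rho_0$ is bounded, and there $\phi-H$ is $O(\eps)$ in $C^{11}$ by the local theory.

As long as $\|\phi-H\|_{L^2_x}$ is small, the implicit function theorem provides a smooth function $h(t,y)$ with the orthogonality property in Theorem~\ref{thm:main}. It vanishes for $|y|\ge t+R$. We write
\[
\phi=H(\cdot-h)+\cU_hu,\qquad u=Pu .
\]
Let $\Box=\partial^\alpha\partial_\alpha=\partial_t^2-\partial_y^2$ and $h_\alpha=\partial_\alpha h$. By \eqref{eq:U},
\[
\cU_h^*\partial_\alpha\phi=\partial_\alpha u-h_\alpha(H'+K_hu),\qquad\cU_h^*\px\phi=H'+(K_h+D)u .
\]
Differentiating once more, we transform \eqref{eq:phi4} into
\begin{equation}\label{eq:u}
(\Box+L)u=P\big((\Box h)K_hu+\mathcal N\big),\qquad
\Box h=-\frac{\jap{\mathcal N,H'}}{M+\jap{K_hu,H'}},
\end{equation}
where
\begin{align*}
\mathcal N&=2h^\alpha K_h\partial_\alpha u-h^\alpha h_\alpha\big(K_hH'+K_h^2u-(\partial_hK_h)u\big)-N^2_h(u)-N_h^3(u),\\
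N^2_h(u)&=6\,\cU_h^*\big(H(\cdot-h)(\cU_hu)^2\big),\qquad N^3_h(u)=2\,\cU_h^*\big((\cU_hu)^3\big).
\end{align*}
The conservation of momentum $\partial^\alpha\jap{\partial_\alpha\phi,\px\phi}=0$ takes the form
\begin{equation}\label{eq:mom}
\partial_\tau(h_\tau-j^0)=\partial_\eta(h_\eta-j^1).
\end{equation}
Here
\[
Mj^0=\jap{u_\tau,(K_h+D)u}-h_\tau\big(2\jap{H',K_hu}+\jap{K_hu,(K_h+D)u}\big),
\]
and $j^1$ is given by the same formula with $\eta$ in place of $\tau$.

From now on $k^2=\rho^{-2}(\xi^2+\frac14)$ is a Fourier multiplier in $\eta$, and $A=\sqrt{L+k^2}$ acts on the range of $P$. Our unknowns are $h$ and
\[
v=\rho^{\frac12}u,\qquad\psi=Av-i\pr v,\qquad\theta=\rho^{-\frac12}(|\xi|h-ih_\tau),\qquad\Psi=\psi+\theta Y_0 .
\]
We write $v=bY+v_c$ and $\psi=\psi_Y+\psi_c$ for the spectral decompositions. We say that $\theta Y_0$, $\psi_Y$, and $\psi_c$ have \emph{mass} $0$, $\mu$, and $2$, respectively. With $F=\rho^{1/2}(\Box+L)u$ we have $\pr^2v+A^2v=F$, and hence
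\begin{equation}\label{eq:Psi}
\pr\Psi=i\mathbf A\Psi-\rho^{-1}\mathcal D\Psi-iF-i\rho^{\frac12}(\Box h)Y_0,
\end{equation}
where
\[
\mathbf A\Psi=A\psi+\rho^{-1}|\xi|\theta Y_0,\qquad\mathcal D\Psi=k^2A^{-2}\Re\psi+\tfrac12\theta Y_0 .
\]
The real-linear operator $\mathcal D$ is bounded and nonnegative, and it preserves blocks.

\subsection{Phases and norms}

The phases that we will encounter are
\begin{equation}\label{eq:phase}
\Phi(\kappa)=\pm m_1\pm\omega_2\pm\omega_3,\qquad\omega_j=\sqrt{m_j^2+\kappa^2},\quad m_1\in\{\mu,2\},\quad m_2,m_3\in\{0,\mu,2\}.
\end{equation}
They satisfy $|\Phi'|=\kappa|\omega_2\pm\omega_3|/(\omega_2\omega_3)$. Thus $|\kappa\Phi'|\le|\Phi|+2$, and each $\Phi$ has at most one positive zero, which is simple. As $\kappa\to\infty$, $|\Phi|$ tends to $m_1$ or to $\infty$. Let $\mathscr R$ be the finite set of all positive zeros. Then for every $c>0$,
\begin{equation}\label{eq:phaselow}
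|\Phi(\kappa)|\gtrsim_c\min\{1,\dist(\kappa,\mathscr R)\}\quad\text{for }\kappa\ge c.
\end{equation}
Since $\mu=\sqrt3$, we can have $\Phi(0)=0$ only if $\{m_2,m_3\}=\{0,m_1\}$. Define
\begin{align*}
\nu(\rho,n)&=\min\big\{1,\dist(n/\rho,\mathscr R)+\rho^{-\frac12}\big\},\\
W(\rho,n)&=\rho^\delta\prod_{\kappa\in\mathscr R}\Big(\rho-\tfrac n\kappa+\sqrt{(\rho-\tfrac n\kappa)^2+n+1}\Big)^\delta .
\end{align*}

\begin{lemma}\label{lem:W}
The function $\rho^{-\delta}W$ increases in $\rho$, and
\[
1\les W\les\rho^{0+},\qquad\pr\log W^{1/\delta}\simeq\frac1{\rho\nu},\qquad W(\rho,n')\les\jap{n-n'}^{\frac14}W(\rho,n).
\]
\end{lemma}
\begin{proof}
The base of each factor in the product lies between $c$ and $C\rho$, and it is comparable to $\rho$ for $\rho\ge C\jap n$. Its logarithmic derivative in $\rho$ is $((\rho-n/\kappa)^2+n+1)^{-1/2}$. This proves all claims but the last. The logarithmic derivative in $n$ is $O(\jap n^{-1/2})$, which proves the last claim if $|n-n'|\le\jap n^{1/2}$. Otherwise the ratio of the two weights is $\les\jap{n+n'}^{C\delta}\les\jap{n-n'}^{2C\delta}$.
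\end{proof}

On a time interval $[\rho_0,\rho_*]$ we use the norms
\[
\|f\|_{\mathsf H}=\sup_{\rho,n}\frac{\jap n^8\|f_n(\rho)\|}{W(\rho,n)},\qquad
\|f\|_{\mathsf L}=\sup_T\sum_n\jap n^{\frac14}\sup_{T\le\rho\le2T}\|f_n(\rho)\|,
\]
and the bootstrap quantity
\[
\mathcal X(\rho_*)=\|\Psi\|_{\mathsf H}+\|h\|_{\mathsf H}+\|\psi\|_{\mathsf L}+\|\rho^{\frac12}\theta\|_{\mathsf L}+\|h\|_{L^\infty_{\rho,\eta}} .
\]
Since $n\|h_n\|\le\rho^{1/2}\|\theta_n\|$, it also controls the $\mathsf L$ norm of $h$, provided that the block $h_0$ is measured in $L^\infty_\eta$.

We call a series $\sum_{r\ge2}\mathcal M_r$ \emph{tame} if $\mathcal M_r$ is a sum of at most $C^r$ expressions with the following properties. Each is $r$-linear in $\Psi,\bar\Psi,h$, contains $\Psi$ or $\bar\Psi$, and adds the $\eta$-frequencies of its inputs. When the inputs are blocks, its norm is at most $C^r$ times the product of their norms, uniformly in $\rho$, with the blocks of $h$ measured in $L^\infty_\eta$.

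For functions with Fourier support of bounded measure, the $L^2_\eta$ norm controls the $L^1$ norm of the Fourier transform. Thus products and bounded bilinear Fourier multipliers in $\eta$ preserve this block bound. Expanding in $h$ by Lemma~\ref{lem:U}, and expanding the denominator in \eqref{eq:u}, we see that $\rho^{1/2}F$, $\rho\Box h$, $j^0$, and $j^1$ are tame.

\begin{lemma}\label{lem:tame}
If $\mathcal M$ is tame and $\mathcal X(\rho_*)\le\eps_1\ll1$, then $\|\mathcal M\|_{\mathsf H}+\|\mathcal M\|_{\mathsf L}\les\eps_1^2$.
\end{lemma}
\begin{proof}
Given input blocks $n_1,\dots,n_r$, the output occupies at most $C^r$ blocks $n$, and $\jap n\le C^r\prod\jap{n_i}$. This gives the $\mathsf L$ bound. Now single out an input with the largest index $n_*$, and let primes denote sums and products over the other inputs. Then $|n-n_*|\le1+\sum'(n_i+1)$, so Lemma~\ref{lem:W} yields
\begin{equation}\label{eq:transfer}
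\jap{n_*}^{-8}W(\rho,n_*)\le C^r\jap n^{-8}W(\rho,n)\prod\nolimits'\jap{n_i}^{\frac14}.
\end{equation}
Given $n$ and the other indices, there are at most $C^r$ values of $n_*$. Use the $\mathsf H$ norm for this input and the $\mathsf L$ norm for the others, and sum $(C\eps_1)^r$ over $r\ge2$.
\end{proof}

\subsection{Normal form}

For $\bar k\ge1$ let $\|f\|_{Z(\bar k)}=\bar k^{-1/2}\|f\|_{L^2_{-5}}+\|f\|_{H^{-1}_{-5}}$.

\begin{proposition}\label{prop:nf}
There is a tame quadratic expression $\cB=P_c\cB$ in $\psi_c,\bar\psi_c$, also bounded from $L^2_{-5}\times L^2_{-5}$ to $L^2_{-10}$, such that $\Psi^\sharp=\Psi+\rho^{-1/2}\cB$ solves
\begin{equation}\label{eq:nf}
\pr\Psi^\sharp=i\mathbf A\Psi^\sharp-\rho^{-1}\mathcal D\Psi^\sharp+\rho^{-\frac12}\cQ+\rho^{-1}\cC .
\end{equation}
Here $\cC$ is tame, $\cQ$ is tame with values in $L^2_5$, and the following statements hold.
\begin{itemize}
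\item[(a)] $\cQ$ is a finite sum of series $\sum_{j\ge0}h^jQ_j(\Psi_1,\Psi_2)$ with $\Psi_1,\Psi_2\in\{\Psi,\bar\Psi\}$. Each $Q_j$ is a bilinear Fourier multiplier in $\eta$. Its symbol at $(\xi_1,\xi_2)$ is a bilinear map in $x$ that satisfies, with $\bar k=1+(|\xi_1|+|\xi_2|)/\rho$,
\begin{equation}\label{eq:Qbound}
|\jap{Q_j(f_1,f_2),f_3}|\le C^{j+1}\|f_i\|_{Z(\bar k)}\prod_{l\ne i}\|f_l\|_{L^2_{-5}},\qquad i=1,2,3 .
\end{equation}
The same bound holds for $\rho\pr Q_j$.
\item[(b)] The form in \eqref{eq:Qbound} vanishes if one argument is $Y_0$ and the other two are both $Y$ or both $\varphi$.
\item[(c)] The part of $P_c\cQ$ in which both inputs have mass $\mu$ is $ib^2G_h$.
\item[(d)] Each term of $\cC$ either takes values in $L^2_5$, or carries a factor $\rho^{-1/2}$, or is obtained from $v_c^3$ or from the pair $(v_c^2,\psi_c)$ by operations that are bounded on $L^2_x$.
\end{itemize}
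\end{proposition}
\begin{proof}
We first examine the quadratic terms in \eqref{eq:Psi}. Those with an input $\theta$ come from $h^\alpha K_h\partial_\alpha u$ and $h^\alpha h_\alpha K_hH'$. They obey \eqref{eq:Qbound} with the $H^{-1}_{-5}$ norm, because $K_h\in\mathfrak S$. The others come from $N_h^2(v)$. Since $A^{-1}$ maps $L^2_{-5}$ to $H^1_{-5}$ and has norm $\les\jap k^{-1}$ on $L^2_{-5}$, a product of two factors $v$ gains $\bar k^{-1}$ in $L^2_{-10}$. By Lemma~\ref{lem:U}, the difference $N_h^2(v)-6P_c(Hv_c^2)$ is localized and obeys \eqref{eq:Qbound}.

Property (b) follows from $\jap{K_hf,f}=0$ and $\jap{N_h^2(f),H'}=6\int HH'f^2=0$ for $f\in\{Y,\varphi\}$, since functions of $L$ act on $Y$ and $\varphi$ as scalars. Property (c) follows from $N^2_h(Y)=e^{-hD}(6HY^2)$.

It remains to remove the term $6i\rho^{-1/2}P_c(Hv_c^2)$. This will produce only quadratic terms with three continuous components, so (b) and (c) are not affected. Let $A_0^2=4-\px^2+k^2$ and $\chi_\pm=A_0v_c\mp i\pr v_c$. Then $v_c=\frac12A_0^{-1}(\chi_++\chi_-)$ and
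\begin{equation}\label{eq:chi}
(\pr\mp iA_0)\chi_\pm=(\pr A_0)v_c\pm iVv_c\mp iP_cF .
\end{equation}
Set $\zeta_j=(p_j,\xi_j/\rho)$, $\zeta_3=\zeta_1+\zeta_2$, $m^2=4+(2\rho)^{-2}$, and, in this proof, $\omega_j=(m^2+|\zeta_j|^2)^{1/2}$. For signs $\iota_1,\iota_2$ define
\[
d=\omega_3^2-(\iota_1\omega_1+\iota_2\omega_2)^2,\qquad
\mathfrak b^0=\frac1{4\omega_1\omega_2d},\qquad\mathfrak b^1=i(\iota_1\omega_1+\iota_2\omega_2)\mathfrak b^0 .
\]
With $\iota=\iota_1\iota_2$ we have $d=-m^2-2\iota\mathsf e$, where
\[
\mathsf e=\omega_1\omega_2-\iota\zeta_1\cdot\zeta_2=\tfrac12\omega_1\omega_2|\mathbf q|^2,\qquad
\mathbf q=\Big(\frac{\zeta_1}{\omega_1}-\iota\frac{\zeta_2}{\omega_2},\frac m{\omega_1},\frac m{\omega_2}\Big)\in\R^4 .
\]
Hence $|d|\ge\mathsf e\ge\frac{m^2}2(\frac{\omega_1}{\omega_2}+\frac{\omega_2}{\omega_1})$. All derivatives of $\mathbf q$ in $p_1,p_2$ are $O(\omega_1^{-1}+\omega_2^{-1})=O(|\mathbf q|)$. Moreover,
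\[
\rho\pr\mathsf e=-\omega_1\omega_2\mathbf q_2^2-\frac1{4\rho^2}\Big(\frac{\omega_1}{\omega_2}+\frac{\omega_2}{\omega_1}\Big).
\]
Thus $d$, $\rho\pr d$, and all their $p$-derivatives are $O(|d|)$. It follows that the symbols $\mathfrak b^0$, $\omega_3\mathfrak b^0$, $p_3\mathfrak b^0$, $\mathfrak b^1$, their images under $\rho\pr$, and all $p$-derivatives of these are $O((|p_1|+\bar k)^{-1})$.

A bilinear multiplier $B$ in $x$ with such a symbol satisfies
\begin{equation}\label{eq:B}
\|B(f,g)\|_{L^2_{\sigma+\sigma'}}\les\bar k^{-\frac12}\|f\|_{L^2_\sigma}\|g\|_{L^2_{\sigma'}},\qquad\sigma,\sigma'\in\R .
\end{equation}
For $\sigma=\sigma'=0$ this is Cauchy-Schwarz in $p_1$. Multiplying the kernel by powers of $x-x_1$ and $x-x_2$ amounts to differentiating the symbol. So if inputs and output are smoothly localized to unit intervals, the bound decays rapidly in their mutual distances. Summation gives \eqref{eq:B}.

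Let $B^j$ be the sum over the signs of the multipliers $\mathfrak b^j$ applied to $(\chi_{\iota_1},\chi_{\iota_2})$. By construction,
\[
\pr B^0=B^1+\mathcal R^0,\qquad\pr B^1+A_0^2B^0=v_c^2+\mathcal R^1 .
\]
In $\mathcal R^j$ either the symbol is differentiated in $\rho$, or one input is replaced by the right-hand side of \eqref{eq:chi}. Set $\cB=6(AP_cHB^0-iP_cHB^1)$. Then
\begin{align*}
\tfrac16(\pr-iA)\cB={}&-iP_c(Hv_c^2)-iP_c(VH-H''-2H'\px)B^0\\
&+AP_cH\mathcal R^0-iP_cH\mathcal R^1+(\pr A)P_cHB^0 .
\end{align*}
The first term gives the desired cancellation. The second term and the parts of $\mathcal R^j$ containing $Vv_c$ obey \eqref{eq:Qbound} by \eqref{eq:B}, and we put them into $\cQ$. Here we used that $A_0A^{-1}$ and $AP_cHA_0^{-1}$ are bounded on each $L^2_\sigma$, uniformly in $k$. All other terms are at least cubic or contain an extra factor $\rho^{-1}$, and we put them into $\cC$. Finally, (d) holds because $N_h^3(v)-2v_c^3$ is localized, and because $\rho^{1/2}P_cF+6P_c(Hv_c^2)$ is localized up to terms with a factor $\rho^{-1/2}$.
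\end{proof}

\section{Energy and Local Decay Bounds}

\begin{proposition}[Global bounds]\label{prop:global}
Under the assumptions of Theorem~\ref{thm:main}, the functions $h$ and $u$ are defined for all $\rho\ge\rho_0$, and $\mathcal X(\rho_*)\les\eps$ uniformly in $\rho_*$.
\end{proposition}
\begin{proof}
The quantity $\mathcal X$ is continuous in $\rho_*$, and $\mathcal X(\rho_0)\les\eps$. It controls $\|\phi-H\|_{L^2_x}$, so the decomposition persists while $\mathcal X$ is small. It therefore suffices to assume $\mathcal X(\rho_*)\le\eps_1:=\eps^{2/3}$ and to prove $\mathcal X(\rho_*)\les\eps$. All times below lie in $[\rho_0,\rho_*]$.

\step{Step 1. Growth bound for $\Psi$}
Fix $n$, and partition the time axis at the points where $W(\cdot,n)^{1/\delta}$ doubles. Each resulting interval $I$ lies in some $[T,2T]$. Since $\rho\nu$ is Lipschitz in $\rho$, Lemma~\ref{lem:W} shows that $\nu(\cdot,n)$ is comparable to a constant $\nu$ on $I$, and that $|I|\les\nu T$. Write $W_I=W(\sup I,n)$. We claim that for these intervals and their subintervals
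\begin{equation}\label{eq:claim}
\Big|\int_I\rho^{-\frac12}\int_\R\jap{\cQ,\overline{\Psi^\sharp_n}}\,d\eta\,d\rho\Big|\les\eps_1^3\jap n^{-16}W_I^2 .
\end{equation}
By Lemma~\ref{lem:tame} the term $\rho^{-1}\cC$ obeys the same bound. The numbers $W_I$ increase geometrically and $\mathcal D\ge0$. So the energy identity for \eqref{eq:nf} and the claim give $\|\Psi^\sharp\|_{\mathsf H}^2\les\eps^2+\eps_1^3$, whence $\|\Psi\|_{\mathsf H}\les\eps$.

To prove \eqref{eq:claim} we may assume that $T$ is large. Set
\[
\mathsf s_l=\sup_I\big(\|\Psi_l\|+\|\cB_l\|+\|\cQ_l\|_{L^2_\eta L^2_5}+\|\cC_l\|+\|h_l\|_{L^\infty_\eta}\big).
\]
By Lemma~\ref{lem:tame},
\begin{equation}\label{eq:env}
\sum_l\jap l^{\frac14}\mathsf s_l\les\eps_1,\qquad\mathsf s_l\les\eps_1\jap l^{-8}W(\sup I,l).
\end{equation}
Since $\pr h=-\rho^{-1/2}\Im\theta$, each $h_l$ is a wave of frequency $0$ and size $C\mathsf s_l$, with $X=Z=L^\infty_\eta$.

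Next let $l\le n+T$ and $\bar k=1+l/T$. Then $\bar k\simeq1$ or $\nu\simeq1$. We show that the components of mass $m$ of $\Psi_l$ and $\Psi_l^\sharp$ are waves of frequency $(m^2+l^2/\rho^2)^{1/2}$ and size $C\mathsf s_l$, with $X=L^2_\eta L^2_{-5}$ and $Z=L^2_\eta Z(\bar k)$. For $m=0$ and $m=\mu$ this is immediate from \eqref{eq:nf}, with $f''=0$. For $m=2$, let $f=P_c\Psi^\sharp_l$ and $\lambda^2=\nu\bar k$. Applying \eqref{eq:hi} for each $\xi$, we obtain
\[
\|f^\hi\|_{L^2_IZ}\les\nu^{-\frac12}\mathsf s_l,\qquad\text{hence}\qquad\|f^\hi\|_{L^1_IZ}\les T^{\frac12}\mathsf s_l .
\]
By \eqref{eq:lo} and \eqref{eq:nf}, the phase-filtered derivative satisfies
\[
\big\|\big(\pr-i\sqrt{4+k^2}\big)f^\lo\big\|_{L^1_IZ}\les\nu\|f^\hi\|_{L^1_IZ}+|I|T^{-\frac12}\mathsf s_l\les\nu T^{\frac12}\mathsf s_l .
\]
So we may take $f'=f^\lo$. The correction $\rho^{-1/2}\cB_l$ can be included in $f''$.

Now expand $\cQ$ as in Proposition~\ref{prop:nf}(a). Decompose all $r=j+2$ inputs into blocks, and decompose $\Psi_1$, $\Psi_2$, and $\Psi_n^\sharp$ according to their masses. As in Lemma~\ref{lem:tame}, single out an input with the largest index $n_*$, which we call the leading input. By \eqref{eq:transfer} and \eqref{eq:env}, the terms that are bounded by
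\begin{equation}\label{eq:good}
C^r\mathsf s_n\prod_i\mathsf s_{n_i}
\end{equation}
sum to the right-hand side of \eqref{eq:claim}. The trivial bound is larger by a factor $T^{1/2}$. Fix a small constant $c_0<\frac12\min\mathscr R$. In each of the following cases we exclude the preceding ones.

\emph{Case 1: $\sum'(n_i+1)>T^{1/2}$.} Then some non-leading index satisfies $l+1>T^{1/2}/r$. The sum of $\jap l^{1/4}\mathsf s_l$ over such $l$ is $\les\eps_1r^7T^{-3}$, so the trivial bound suffices.

\emph{Case 2: a non-leading input is a block of $\theta$.} The bound on $\|\rho^{1/2}\theta\|_{\mathsf L}$ gains $T^{-1/2}$, and the trivial bound suffices.

\emph{Case 3: $n\ge c_0T$ and the leading input is a block of $h$.} Now $n_*=n+O(T^{1/2})\gtrsim T$, so $\|h_{n_*}\|_{L^\infty_\eta}\les T^{-1/2}\mathsf s_{n_*}$. This gives \eqref{eq:good}.

In the remaining cases we change the frequencies by $O(T^{-1/2})$, replacing the non-leading indices by $0$ and $n_*$ by $n$. The hypothesis of Lemma~\ref{lem:osc} on the multilinear form follows from \eqref{eq:Qbound}. Indeed, the parameter $\bar k$ in \eqref{eq:Qbound} is $\gtrsim1+l/T$ for each of the three blocks of $\Psi$ or $\Psi^\sharp$ involved.

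\emph{Case 4: $n\ge c_0T$.} The sum of the frequencies is $\Phi(n/\rho)$ for a phase as in \eqref{eq:phase}. By \eqref{eq:phaselow}, either $\nu\les T^{-1/2}$ or $|\Phi|\gtrsim\nu$ on $I$. Lemma~\ref{lem:osc} gives \eqref{eq:good}.

\emph{Case 5: $n<c_0T$.} Here $\nu\simeq1$, and the sum of the frequencies is $\pm m_1\pm m_2\pm m_3+O(c_0)$ with $m_1\ne0$. For small $c_0$, Lemma~\ref{lem:osc} applies unless $\{m_2,m_3\}=\{0,m_1\}$. In this exceptional case the term vanishes if $m_1=\mu$, by Proposition~\ref{prop:nf}(b). If $m_1=2$, we split both continuous factors by Lemma~\ref{lem:subtract}. The term with two copies of $\varphi$ vanishes, again by Proposition~\ref{prop:nf}(b). Every other term contains a factor $f^\flat$. By \eqref{eq:J} and \eqref{eq:nf}, this factor satisfies $\|f^\flat\|_{L^2_IX}\les\mathsf s_l$, where $l$ is its block. Cauchy-Schwarz in time gives \eqref{eq:good}. This proves \eqref{eq:claim}.

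\step{Step 2. Growth bound for $h$}
By \eqref{eq:mom},
\[
(\partial_\tau\mp\partial_\eta)(h_\tau-j^0\pm h_\eta)=\partial_\eta(\pm j^0-j^1).
\]
Since $j^0,j^1$ are tame and $\int_0^\tau W\,d\tau'\le W/\delta$, it follows that $\|(h_\tau,h_\eta)_n\|\les\eps\jap n^{-7}W$. We divide by $n$ if $n\ge1$, and we integrate in $\tau$ if $n=0$. This gives $\|h\|_{\mathsf H}\les\eps$. We have also shown that
\begin{equation}\label{eq:slow}
\|\psi\|_{H^4_\eta L^2_x}+\|h\|_{H^4_\eta}+\rho^{\frac12}\|\theta\|_{H^4_\eta}\les\eps\rho^{0+}.
\end{equation}

\step{Step 3. Local decay for $\psi_c$}
We now work in the spaces $\cH_\sigma=H^2_\eta L^2_\sigma$, using that $H^2_\eta$ is an algebra. Power series in $h$ cost only a factor $\rho^{0+}$, because $\|h\|_{L^\infty}\le\eps_1$. We write $L^q_T$ for norms in $\rho$ over $[T,2T]$.

By \eqref{eq:slow}, replacing $A$ by $\Lambda$ causes errors $O(\eps\rho^{-2+})$, and $\pr^2v_c+Lv_c=O(\eps\rho^{-1/2+})$ in $\cH_0$. Divide $[T,2T]$ into intervals of length $T^{1/2}$. On each of them apply the Strichartz estimate for fixed $\eta$, followed by H\"older's inequality in time. This yields
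\begin{equation}\label{eq:str}
\|v_c\|_{L^2_TH^2_\eta L^6_x}\les\eps T^{\frac14+\frac16+}=\eps T^{\frac5{12}+}.
\end{equation}
By Proposition~\ref{prop:nf}(c),(d), together with \eqref{eq:slow} and \eqref{eq:str}, the function $\psi_c^\sharp=P_c\Psi^\sharp$ solves
\begin{equation}\label{eq:psic}
\pr\psi_c^\sharp=i\Lambda\psi_c^\sharp+i\rho^{-\frac12}b^2G_h+\rho^{-\frac12}\cQ'+F_1+F_2 .
\end{equation}
Here $\cQ'$ collects the terms of $P_c\cQ$ with no input $\theta$ and at least one continuous input, and
\begin{equation}\label{eq:F12}
\|F_1\|_{\cH_5}\les\eps\rho^{-1+},\qquad\|F_2\|_{L^1_T\cH_0}\les\eps T^{-\frac1{12}+}.
\end{equation}
Using \eqref{eq:lo} and \eqref{eq:hi} with $k\equiv0$ and $\lambda=T^{-1/3}$, we find that
\begin{equation}\label{eq:loc}
\|\psi_c\|_{L^2_T\cH_{-5}}\les\eps T^{0+}\big(\lambda^{-1}+\lambda^{\frac12}T^{\frac12}\big)\les\eps T^{\frac13+},\qquad
\|\rho^{-\frac12}\cQ'\|_{L^2_T\cH_5}\les\eps T^{-\frac16+}.
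\end{equation}
In the same way, a free continuous wave of norm one is $O(T^{1/3})$ in $L^2_TL^2_{-5}$.

We claim that for every interval $I\subset[T,2T]$,
\begin{equation}\label{eq:two}
\Big\|\int_I\rho^{-\frac12}e^{-i\rho\Lambda}\cQ'\,d\rho\Big\|_{\cH_0}
+\Big\|\int_I\rho^{-\frac12}e^{-i\mu\rho}\jap{N_h^2(v_c),Y}\,d\rho\Big\|_{H^2_\eta}\les\eps T^{-\frac1{18}+}.
\end{equation}
We argue by duality with $H^{-2}_\eta$. Apart from the powers of $h$, both expressions become trilinear forms in two components of $\psi$ or $\bar\psi$ and one free wave. At least two of these three factors are continuous. As in Step 1, all factors are waves with $\nu=1$, now with norms $H^{\pm2}_\eta L^2_{-5}$ and frequencies in $\{\pm\mu,\pm2\}$. No three of these frequencies sum to zero.

Split one continuous factor with $\lambda=T^{-1/9}$. If it is a component of $\psi$, we split $\psi_c^\sharp$ and add the correction $\rho^{-1/2}\cB$ to the high part. By \eqref{eq:lo} and \eqref{eq:hi}, the low part is a wave whose size is smaller by a factor $\lambda^{1/2}=T^{-1/18}$, and we apply Lemma~\ref{lem:osc}. For the high part we use \eqref{eq:hi}, and for the other continuous factor we use \eqref{eq:loc} or its analogue for free waves. Cauchy-Schwarz in time gives the factor $T^{-1/2}\lambda^{-1}T^{1/3+}=T^{-1/18+}$. This proves \eqref{eq:two}.

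\step{Step 4. The radiation seen by the internal mode}
Let $z=e^{-i\mu\rho}(b-i\mu^{-1}\pr b)$. Then
\begin{equation}\label{eq:z}
b=\Re(ze^{i\mu\rho}),\qquad\pr z=-i\mu^{-1}e^{-i\mu\rho}(\pr^2+\mu^2)b,\qquad\|\pr z\|_{H^2_\eta}\les\eps\rho^{-\frac12+}.
\end{equation}
By Lemma~\ref{lem:G} and \eqref{eq:32}, the function $\mathcal G(s)=\jap{G,\Lambda^{-1}\sin(s\Lambda)G}$ is $O(\jap s^{-3/2})$. Set $\beta_j=\int_0^\infty\mathcal G(s)e^{-ij\mu s}\,ds$. We claim that
\begin{equation}\label{eq:Gv}
\Big\|\jap{G_h,v_c}+\tfrac12\rho^{-\frac12}\big(\beta_0|z|^2+\Re(\beta_2z^2e^{2i\mu\rho})\big)\Big\|_{L^2_TH^2_\eta}\les\eps T^{-\frac1{48}+}.
\end{equation}
We may assume that $T$ is large. By \eqref{eq:slow}, \eqref{eq:loc}, and the local bound for $\cB$, we may replace $v_c$ by $\Lambda^{-1}\Re\psi_c^\sharp$. We apply Duhamel's formula to \eqref{eq:psic}, starting at time $T_1=T^{1/4}$, and we use $G_h=JG_h^1$. By \eqref{eq:J}, \eqref{eq:F12}, and \eqref{eq:loc}, the sources $\cQ'$, $F_1$, $F_2$ and the datum $T_1^{-1/2}\cB(T_1)$ contribute $O(\eps T_1^{-1/12}T^{0+})$.

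For the datum $\psi_c(T_1)$ we use \eqref{eq:supp}. On $|x|>\rho$ we have $u=H-H(\cdot-h)-(\cU_h-1)u$, which is localized. On $|x|\le\rho$ the weight $\jap x^3$ is $O(\rho^3)$. Hence $\|\psi_c(T_1)\|_{\cH_3}\les\eps T_1^{3+}$, and by \eqref{eq:32} this datum contributes $O(\eps T^{3/4-1+})$.

The remaining contribution is
\[
-\int_0^{\rho-T_1}(\rho-s)^{-\frac12}b(\rho-s)^2\jap{G_{h(\rho)},\Lambda^{-1}\sin(s\Lambda)G_{h(\rho-s)}}\,ds .
\]
For $s\le T/2$, the functions $z$ and $h$ change by $O(\eps T^{0+}\min\{1,sT^{-1/2}\})$ in $H^2_\eta$ between the times $\rho-s$ and $\rho$. By \eqref{eq:32} we may therefore freeze $z$, $h$, and the factor $(\rho-s)^{-1/2}$ at time $\rho$, and extend the integral to $(0,\infty)$. The error is $O(\eps T^{-3/4+})$ for each $\rho$. Since
\[
\big(\Re(ze^{i\mu(\rho-s)})\big)^2=\tfrac12|z|^2+\tfrac12\Re(z^2e^{2i\mu(\rho-s)}),
\]
this proves \eqref{eq:Gv}.

\step{Step 5. Asymptotics of $z$}
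We project \eqref{eq:u} onto $Y$ and use $\jap{K_hY,Y}=0$. With real constants $c_2,c_3$ we obtain
\[
(\pr^2+\mu^2)b=-\rho^{-\frac12}\big(c_2b^2+2b\jap{G_h,v_c}+\jap{N_h^2(v_c),Y}\big)-c_3\rho^{-1}b^3+E,
\]
where $\|E\|_{H^2_\eta}\les\rho^{-1+}\|\psi_c\|_{\cH_{-5}}+\eps\rho^{-3/2+}$. Insert this into \eqref{eq:z} and integrate over $[\rho_1,\rho_2]\subset[T,2T]$. The terms $E$ and $\jap{N_h^2(v_c),Y}$ are controlled by \eqref{eq:loc} and \eqref{eq:two}. For $\jap{G_h,v_c}$ we substitute \eqref{eq:Gv}.

The term $c_2b^2$ contributes
\[
\frac{ic_2}{4\mu}\rho^{-\frac12}\big(z^2e^{i\mu\rho}+2|z|^2e^{-i\mu\rho}+\bar z^2e^{-3i\mu\rho}\big)
\]
to $\pr z$, and the rest of $\pr z$ is $O(\rho^{-1/2+}\|\psi_c\|_{\cH_{-5}}+\eps\rho^{-1+})$. One integration by parts thus converts it into cubic terms with purely imaginary coefficients, up to $O(\eps T^{-1/6+})$. Another integration by parts bounds all oscillating cubic terms by $\eps T^{-1/2+}$. The only cubic term that does not oscillate is $\rho^{-1}|z|^2z$. The real part of its coefficient comes from $\beta_2$ alone. By Lemma~\ref{lem:G} it equals
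\[
\frac{\Im\beta_2}{4\mu}=-\frac\pi{8\mu}\int\delta_0\big(\sqrt{4+p^2}-2\mu\big)\frac{|\tilde G(p)|^2}{\sqrt{4+p^2}}\,dp=-\frac{\pi|\tilde G(\sqrt8)|^2}{4\mu\sqrt8}=-\Gamma,
\]
where $\delta_0$ is the Dirac measure. Hence, with $c=-\Gamma+i\beta$ for an absolute constant $\beta\in\R$,
\begin{equation}\label{eq:ode}
\Big\|z(\rho_2)-z(\rho_1)-\int_{\rho_1}^{\rho_2}c|z|^2z\,\frac{d\rho}\rho\Big\|_{H^2_\eta}\les\eps\rho_1^{-\frac1{50}} .
\end{equation}
By dyadic summation this holds for all $\rho_1\le\rho_2$.

Let $z^\sharp(\rho)=z(\rho_*)-\int_\rho^{\rho_*}c|z|^2z\,d\rho'/\rho'$. Then $z^\sharp-z=O(\eps\rho^{-1/50})$ in $H^2_\eta$, and so
\[
\partial_\tau z^\sharp=c|z^\sharp|^2z^\sharp+E',\qquad\|E'\|_{H^2_\eta}\les\eps^3\rho^{-\frac1{60}} .
\]
The flow of the equation without $E'$ is $S_\tau(a)=a(1+2\Gamma\tau|a|^2)^{c/(2\Gamma)}$. Its real differential has determinant $(1+2\Gamma\tau|a|^2)^{-2}$. Thus for $|a|\le1$ the derivatives of $S_\tau$ and of $(dS_\tau)^{-1}$ grow at most polynomially in $\tau$. By variation of constants, $z^\sharp=S_\tau(a(\tau))$, where $\partial_\tau a=dS_\tau(a)^{-1}E'$ and $a(0)=z^\sharp(\rho_0)$. Since $E'$ decays exponentially in $\tau$, the function $a(\tau)$ stays $O(\eps)$ in $H^2_\eta$. Denoting its final value by $a$, we conclude that
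\begin{equation}\label{eq:zasym}
\|a\|_{H^2_\eta}\les\eps,\qquad\|z-S_\tau(a)\|_{H^2_\eta}\les\eps\rho^{-\frac1{100}} .
\end{equation}
Because $\Gamma>0$, we have the pointwise bound
\begin{equation}\label{eq:S}
|S_\tau(a)|+|\partial_\eta S_\tau(a)|\les(1+\tau|a|^2)^{-\frac12}(|a|+|\partial_\eta a|).
\end{equation}
So $S_\tau(a)$ and $\partial_\tau S_\tau(a)$ are $O(\eps)$ in $H^1_\eta$. Note that $\sum_n\jap n^{1/4}\|f_n\|\les\|f\|_{H^1_\eta}$, and that a uniform $H^2_\eta$ bound controls the $\mathsf L$ norm. We obtain $\|\psi_Y\|_{\mathsf L}\les\eps$.

\step{Step 6. Uniform bound for $\psi_c$}
We have $\int_0^\infty|a|^2(1+\tau|a|^2)^{-2}d\tau\le1$. Thus \eqref{eq:zasym}, \eqref{eq:S}, and $\|h\|_{W^{1,\infty}_\eta}\les\eps_1$ imply
\begin{equation}\label{eq:source}
\|\rho^{-\frac12}b^2(G_h,G^1_h)\|_{L^2([\rho_0,\rho_*];H^1_\eta L^2_3)}\les\eps .
\end{equation}
Let $\psi^\circ$ solve $\pr\psi^\circ=i\Lambda\psi^\circ+i\rho^{-1/2}b^2G_h$ with $\psi^\circ(\rho_*)=\psi_c^\sharp(\rho_*)$. We estimate $\psi_c^\sharp-\psi^\circ$ from \eqref{eq:psic}, using \eqref{eq:two} for $\cQ'$ and \eqref{eq:F12} for $F_2$. Tested against a free wave, $F_1$ contributes $O(\eps T^{-1/2+}T^{1/3})$ on $[T,2T]$. Therefore
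\begin{equation}\label{eq:circ}
\|\psi_c-\psi^\circ\|_{\cH_0}\les\eps\rho^{-\frac1{20}},
\end{equation}
and in particular $\|\psi^\circ(\rho_0)\|_{\cH_0}\les\eps$. Now apply both estimates in \eqref{eq:J} to each block. By \eqref{eq:source},
\begin{equation}\label{eq:circ2}
\sum_n\jap n^2\sup_\rho\|\psi_n^\circ\|^2+\|J\psi^\circ\|^2_{L^2_\rho H^1_\eta L^2_{-3}}\les\eps^2 .
\end{equation}
Together with \eqref{eq:circ} this gives $\|\psi_c\|_{\mathsf L}\les\eps$.

\step{Step 7. Uniform bounds for $h$}
The main part of $Mj^0$ is the momentum $\jap{u_\tau,Du}=\jap{\pr v_c,Dv_c}$ of the radiation. We write $j^0=j^\circ+j'$ with $Mj^\circ=-\jap{\Im\psi^\circ,J\Re\psi^\circ}$. Since $\jap{K_hY,Y}=0$, the bounds \eqref{eq:slow} and \eqref{eq:circ} give
\[
\|j'\|_{H^2_\eta}+\|j^1\|_{H^2_\eta}\les\eps^2\rho^{-\frac1{20}+}+\eps\rho^{0+}\|\psi_c\|_{\cH_{-5}} .
\]
The antisymmetry of $D$ gives $M\pr j^\circ=-\rho^{-1/2}b^2\jap{G_h,J\Re\psi^\circ}$. Using \eqref{eq:loc}, \eqref{eq:source}, and \eqref{eq:circ2}, we conclude that
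\begin{equation}\label{eq:j}
\int\big(\|\partial_\tau j^\circ\|_{H^1_\eta\cap L^1_\eta}+\|j'\|_{H^2_\eta}+\|j^1\|_{H^2_\eta}\big)\,d\tau\les\eps^2 .
\end{equation}
Let $h^{\rm free}$ solve $(\partial_\tau^2-\partial_\eta^2)h^{\rm free}=0$ with data $(h,h_\tau-j^0+j^\circ)$ at $\tau=0$. These data are $O(\eps)$ in $H^2\times(H^1\cap L^1)$. By \eqref{eq:mom} and d'Alembert's formula,
\begin{equation}\label{eq:dal}
\begin{aligned}
h=h^{\rm free}&+\frac12\int_0^\tau\int_{|\eta'-\eta|\le\tau-\sigma}\partial_\tau j^\circ(\sigma,\eta')\,d\eta'\,d\sigma\\
&+\frac12\sum_\pm\int_0^\tau(j'\mp j^1)\big(\sigma,\eta\pm(\tau-\sigma)\big)\,d\sigma .
\end{aligned}
\end{equation}
Hence $\|h\|_{L^\infty}\les\eps$ by \eqref{eq:j}. Differentiating \eqref{eq:dal} and estimating each block, we also obtain $\|h_\eta\|_{\mathsf L}+\|h_\tau-j'\|_{\mathsf L}\les\eps$. Finally, $\|j'\|_{\mathsf L}\le\|j^0\|_{\mathsf L}+\|j^\circ\|_{\mathsf L}\les\eps_1^2$ by Lemma~\ref{lem:tame} and \eqref{eq:circ2}. So $\|\rho^{1/2}\theta\|_{\mathsf L}\les\eps$.

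We have bounded every term in $\mathcal X(\rho_*)$ by $C\eps$, which closes the bootstrap.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

By Proposition~\ref{prop:global}, the estimates of the preceding section hold for all times. The error integrals in Steps 5 and 6 converge as $\rho_*\to\infty$. We may therefore define $z^\sharp$, $a$, and $\psi^\circ$ by their limits, and then \eqref{eq:zasym} and \eqref{eq:j} hold on $[\rho_0,\infty)$. We set $w=\cU_hu$.

\step{Internal mode}
By Lemma~\ref{lem:U}, $\jap{w,Y(\cdot-h)}=\rho^{-1/2}\Re(ze^{i\mu\rho})$. Thus (iii) follows from \eqref{eq:zasym}.

\step{Displacement}
By \eqref{eq:j} and \eqref{eq:dal},
\[
h=F_+(\tau+\eta)+F_-(\tau-\eta)+o(1)\quad\text{as }\tau\to\infty,
\]
uniformly in $\eta$, where $F_\pm$ are continuous and have finite limits at $\pm\infty$. We have $\tau\pm\eta=\log(1+(t\pm y)/\rho_0)$. Accordingly we set $f_\pm(s)=F_\pm(\log(1+s/\rho_0))$ for $s>-\rho_0$, and $f_\pm(s)=F_\pm(-\infty)$ otherwise. This proves (ii) in the region $|y|\le t+R$, where $\rho\ge t^{1/2}$.

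Outside this region $h$ vanishes. Letting $\tau\to\infty$ along characteristics there shows that $f_\pm(s)=-f_\mp(+\infty)$ for $s\le-R$. So the convergence holds uniformly in this region as well. The last assertion in (ii) follows once we have proved (i).

\step{Decay}
It remains to prove the bound for $w$ in \eqref{eq:decay}. We argue along rays, as in \cite{Kl,DFX}. For fixed $\eta$ let
\[
\mathcal E=\tfrac12\|\pr v\|_{L^2_x}^2+\tfrac12\jap{Lv,v}+\int_\R\Big(2\rho^{-\frac12}H(x-h)(\cU_hv)^3+\tfrac12\rho^{-1}(\cU_hv)^4\Big)dx .
\]
Since $v=Pv$ is small, $\mathcal E\simeq\|\pr v\|^2_{L^2_x}+\|v\|_{H^1_x}^2$. We differentiate $\mathcal E$ using \eqref{eq:u}. The terms $N_h^2$ and $N_h^3$ cancel against the derivative of the integral through $v$, and $\jap{K_h\pr v,\pr v}=0$. Proposition~\ref{prop:global} gives $|\pr h|+\rho^{-1}|h_\eta|\les\eps/\rho$, and \eqref{eq:slow} bounds the $\eta$-derivatives of $v$. It follows that
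\[
|\pr\mathcal E|\les\big(|\Box h|+\rho^{-\frac32}\big)\mathcal E+\eps\rho^{-\frac32}\mathcal E^{\frac12}.
\]
Because $\jap{N_h^2(Y),H'}=0$, we have $|\Box h|\les\rho^{-1+}\|\psi_c\|_{\cH_{-5}}+\rho^{-3/2+}$. This is integrable in $\rho$ by \eqref{eq:loc}.

If $e^{|\eta|}\ge\rho_0$, then $\mathcal E=0$ at $\rho=e^{|\eta|}$ by \eqref{eq:supp}. Otherwise we start from $\mathcal E(\rho_0)\les\eps^2$. In both cases Gronwall's inequality gives $\mathcal E^{1/2}\les\eps e^{-|\eta|/2}$. Hence
\[
\|w\|_{H^1_x}\les\eps\big(\rho e^{|\eta|}\big)^{-\frac12}\le\eps(t+\rho_0)^{-\frac12}.
\]
For $\rho\le\rho_0$ the bounds \eqref{eq:decay} follow from the local theory. The proof of Theorem~\ref{thm:main} is complete. \qed

\begin{remark}\label{rem:sharp}
Fix data whose projection onto $Y(x)$ is not identically zero, and multiply them by a small factor $\eps$. At each fixed $\rho$, the function $z/\eps$ converges as $\eps\to0$ to the corresponding function $z^{\rm lin}$ for the linearized equation. For that equation $\pr^2\hat b+(\mu^2+k^2)\hat b=0$, and $k^2$ is integrable in $\rho$ for each $\xi$. So $\|z^{\rm lin}(\rho)\|_{L^2_\eta}$ is bounded from below as $\rho\to\infty$. Evaluating \eqref{eq:zasym} at one large value of $\rho$ shows that $\|a\|_{L^2_\eta}\gtrsim\eps$ for small $\eps$.
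\end{remark}

\end{document}
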